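\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Gradient systems with unequal diffusion]{Liouville theorems and universal estimates in parabolic gradient systems with unequal diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the system $A(x,t)u_t=\Delta u+\nabla F(u)$, where $F\in C^1(\R^N)$ is homogeneous of degree $p+1$, the exponent $p>1$ satisfies $(n-2)p<n+2$, and $u$ takes values in a closed cone.

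For $A=I$, Quittner [Duke Math. J. 170 (2021); Partial Differ. Equ. Appl. 3 (2022)] proved that the parabolic Liouville theorem follows from the elliptic one. His argument uses the monotonicity formula of Giga and Kohn, for which all components must diffuse at the same rate.

We prove this implication, in the whole space and in a half-space, for every bounded, measurable and uniformly positive definite matrix $A$. For parabolic Gross--Pitaevskii systems with arbitrary diffusion coefficients we deduce a Liouville theorem in the optimal range of exponents and universal type~I blowup estimates. An explicit example shows that the Giga--Kohn classification of self-similar profiles, by contrast, is false for unequal constant diffusion coefficients.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

We investigate entire solutions and a priori estimates for the parabolic system
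\begin{equation}\label{sys: main}
A(x,t)u_t=\Delta u+f(u),\qquad f=\nabla F,
\end{equation}
where $x\in\R^n$, $u=(u_1,\dots,u_N)$, $A$ is a positive definite $N\times N$ matrix, and $f$ is homogeneous of degree $p>1$. The prototype is the parabolic Gross--Pitaevskii system
\begin{equation}\label{sys: GP}
\partial_tu_i=d_i\Delta u_i+\sum_{j=1}^N\beta_{ij}u_i^ru_j^{r+1},\qquad u_i\geq0,\quad i=1,\dots,N,
\end{equation}
with $d_i>0$, $\beta_{ij}=\beta_{ji}$, $r>0$ and $p=2r+1$. The functions $\sqrt{d_i}\,u_i$ solve a system of the form \eqref{sys: main} with $A=\diag(1/d_1,\dots,1/d_N)$.

A Liouville theorem asserts that zero is the only solution defined for all $x$ and all $t\in\R$. By the rescaling method of Pol\'a\v cik, Quittner and Souplet \cite{PQS1,PQS2}, it yields blowup and decay estimates whose constants do not depend on the solution. For positive solutions one cannot go beyond the Sobolev exponent
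\[
p_S:=\frac{n+2}{n-2}\quad\text{if }n\geq3,\qquad p_S:=\infty\quad\text{if }n\leq2.
\]
For the scalar equation $u_t=\Delta u+u^p$, the following is known.
\begin{itemize}
\item There is no positive steady state if $p<p_S$ (Gidas and Spruck \cite{GS}).
\item There is no positive entire solution if $p<n(n+2)/(n-1)^2$ (Bidaut-V\'eron \cite{BV}).
\item There is no positive entire solution if $p<p_S$ (Quittner \cite{Q21}).
\end{itemize}
The last result has recently been extended to metric measure spaces \cite{RCD}. Guo, Wang and Yuan \cite{GWY} treated equations and Gross--Pitaevskii systems with H\'enon weights by means of a uniform local energy bound.

We turn to systems with equal diffusion, that is, $A=I$. Phan and Souplet \cite{PS} adapted the integral estimates of \cite{BV} to the cooperative system \eqref{sys: GP}. Quittner treated gradient systems first for $(n-2)p<n$ \cite{Q16}. He then showed for all $p<p_S$ that the parabolic Liouville theorem follows from the elliptic one \cite{Q21}. In \cite{Q22} he removed the positivity assumptions on the nonlinearity, admitted sign-changing solutions, and covered the half-space.

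The proofs in \cite{Q16,Q21,Q22} rest on the energy of Giga and Kohn \cite{GK}, which is weighted by the backward heat kernel. So do the type~I estimates for sign-changing solutions in \cite{GMS,MTZ}. When the $d_i$ differ, every component has its own heat kernel, while the potential $F(u)$ can carry only one weight. The monotonicity is then lost. To our knowledge, it has remained open whether the Liouville theorem for \eqref{sys: GP} holds up to $p_S$ in this case, even for two components with cubic coupling in three dimensions. We answer this question affirmatively.

Our standing assumptions are that $1<p<p_S$, that
\begin{equation}\label{h: F}
F\in C^1(\R^N),\qquad F(\lambda\xi)=\lambda^{p+1}F(\xi)\quad\text{for all }\lambda\geq0,\ \xi\in\R^N,
\end{equation}
and that $A$ is measurable and satisfies, for some $a\in(0,1]$,
\begin{equation}\label{h: A}
A(x,t)\xi\cdot\xi\geq a|\xi|^2,\qquad |A(x,t)\xi|\leq a^{-1}|\xi|\qquad\text{for all }\xi\in\R^N.
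\end{equation}
The matrix $A$ need not be symmetric. Solutions take values in a closed cone $K\subset\R^N$, by which we mean a nonempty closed set with $\lambda K\subset K$ for all $\lambda\geq0$. The main example is $K=[0,\infty)^N$. The elliptic Liouville property reads
\begin{equation}\label{h: L}
\text{every bounded weak solution }U:\R^n\to K\text{ of }\Delta U+f(U)=0\text{ is zero.}\tag{L}
\end{equation}
We write $\R^n_+=\{x_n>0\}$. A \emph{strong solution} is a function that belongs to $W^{2,1}_2\cap L^{2p}$ on bounded subsets of its domain and satisfies \eqref{sys: main} almost everywhere.

Condition \eqref{h: L} is obviously necessary for a parabolic Liouville theorem in $\R^n\times\R$. Our first result says that it is sufficient. No growth condition is imposed on the solution.

\begin{theorem}\label{thm: Liouville}
Let $1<p<p_S$, and assume \eqref{h: F}, \eqref{h: A} and \eqref{h: L}. Let $\Omega=\R^n$ or $\Omega=\R^n_+$. If $u:\Omega\times\R\to K$ is a strong solution of \eqref{sys: main} with $u=0$ on $\partial\Omega\times\R$, then $u\equiv0$.
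\end{theorem}

For diagonal $A$, scalar parabolic regularity theory is available and we obtain pointwise bounds.

\begin{theorem}\label{thm: universal}
Let $1<p<p_S$ and $T\in(0,\infty]$. Assume \eqref{h: F}, \eqref{h: A} and \eqref{h: L}, and let $A$ be diagonal.
\begin{enumerate}
\item[(i)] There is $C=C(n,p,F,K,a)$ with the following property. If $\Omega\subset\R^n$ is open and $u\in W^{2,1}_{n+1,\mathrm{loc}}(\Omega\times(0,T))$ is a $K$-valued solution of \eqref{sys: main}, then
\begin{equation}\label{eq: interior estimate}
|u(x,t)|\leq C\left(t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}+\dist(x,\partial\Omega)^{-\frac2{p-1}}\right).
\end{equation}
\item[(ii)] Let $A$ be constant, let $\Omega$ be a bounded smooth domain, and let $\kappa\geq0$ and $\theta\in[0,p)$. There is $C=C(\Omega,p,F,K,A,\kappa,\theta)$ with the following property. If $u\in C^{2,1}(\overline\Omega\times(0,T))$ is $K$-valued,
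\[
|Au_t-\Delta u-f(u)|\leq\kappa(1+|u|^\theta),
\]
and either $u=0$ or $\partial_\nu u=0$ on $\partial\Omega\times(0,T)$, then
\begin{equation}\label{eq: global estimate}
\|u(\cdot,t)\|_{L^\infty(\Omega)}\leq C\left(1+t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}\right),\qquad 0<t<T.
\end{equation}
\end{enumerate}
\end{theorem}

Thus blowup occurs at most at the self-similar rate, whatever the diffusion coefficients are. For $A=I$ and $p<p_S$, the argument of \cite{GK} gives more: every bounded backward self-similar profile is constant. This part of the theory does not survive.

\begin{theorem}\label{thm: profile}
Let $n=1$, $N=3$ and $p=3/2$. There exist a constant diagonal matrix $A$ with positive entries, a function $F$ that satisfies \eqref{h: F} and is smooth and positive on $\R^3\setminus\{0\}$, and a closed cone $K\subset[0,\infty)^3$ satisfying \eqref{h: L}, such that \eqref{sys: main} has a solution
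\[
u(x,t)=(-t)^{-2}\,U\big(x/\sqrt{-t}\big),\qquad x\in\R,\ t<0,
\]
whose profile $U:\R\to K$ is smooth, bounded and not constant.
\end{theorem}

\begin{remark}
(i). The main step is the purely elliptic Proposition~\ref{prop: energy}. It bounds the local energy of an arbitrary $K$-valued function $v$ by a constant plus a small multiple of a weighted integral of $|\Delta v+f(v)|^2$. For a solution of \eqref{sys: main}, this integral is comparable to the dissipation, which in turn is bounded by the local energy. Hence both are universally bounded, and scaling finishes the proof. For $N=1$ and $A=1$, this is a short derivation of the theorem of \cite{Q21} from that of \cite{GS}.

(ii). Several ingredients have precedents. Bidaut-V\'eron \cite{BV} combined an elliptic inequality at fixed times, namely that of \cite{GS}, with the energy identity. Winkler \cite{Wi} estimated an energy by its dissipation in his blowup proof for the Keller--Segel system. The radius $\rho$ in Section~\ref{sec: energy} is a nonlinear version of Shen's critical radius \cite{Sh}, and the choice of points there is the doubling argument of \cite{PQS1}. The use of a Rellich identity in half-spaces goes back to Esteban and Lions \cite{EL}. The ansatz behind Theorem~\ref{thm: profile} is modelled on Galaktionov's explicit rational profile for the supercritical equation $u_t=\Delta u+u^2$; see \cite{SGKM}.

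(iii). Since $A$ is merely measurable, it may depend on the solution. For instance, Theorem~\ref{thm: Liouville} applies to nonnegative solutions of $u_t+b|u_t|=\Delta u+u^p$ with $|b|<1$. The gradient structure is essential to the proof, and we make no claim about the system $u_t-\Delta u=v^p$, $v_t-\Delta v=u^q$.
\end{remark}

For the prototype we obtain an unconditional statement. Recall that $(\beta_{ij})$ is \emph{strictly copositive} if $\sum_{i,j}\beta_{ij}z_iz_j>0$ for all $z\in[0,\infty)^N\setminus\{0\}$.

\begin{corollary}\label{cor: GP}
Let $d_1,\dots,d_N>0$ be arbitrary, and let $(\beta_{ij})$ be symmetric. Suppose that
\begin{enumerate}
\item[(a)] $\beta_{ij}\geq0$ and $\beta_{ii}>0$ for all $i,j$, and $1<p=2r+1<p_S$; or
\item[(b)] $(\beta_{ij})$ is strictly copositive, $r=1$ and $n\leq3$.
\end{enumerate}
Then \eqref{sys: GP} has no nontrivial nonnegative classical solution in $\R^n\times\R$, and none in $\R^n_+\times\R$ that vanishes on the boundary. Its nonnegative classical solutions in $\Omega\times(0,T)$ satisfy \eqref{eq: interior estimate}. In a bounded smooth domain with homogeneous Dirichlet or Neumann conditions, they satisfy \eqref{eq: global estimate}.
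\end{corollary}

The range in (a) is optimal. Indeed, for $p\geq p_S$ the scalar equation has positive steady states, and these give steady states of \eqref{sys: GP} with one nonzero component.

Section~\ref{sec: prelim} collects the energy identity and two elliptic inequalities. In Section~\ref{sec: energy} we estimate the energy of approximate steady states. Theorem~\ref{thm: Liouville} is proved in Section~\ref{sec: Liouville}, and Theorem~\ref{thm: universal} and Corollary~\ref{cor: GP} in Section~\ref{sec: universal}. Section~\ref{sec: profile} contains the example.

\section{Preliminaries. Energy identity and elliptic inequalities}\label{sec: prelim}

In Sections~\ref{sec: prelim}--\ref{sec: Liouville} we assume $1<p<p_S$, \eqref{h: F} and \eqref{h: L}. Unless stated otherwise, $C$ denotes a constant depending only on $n$, $p$, $F$ and $K$, whose value may change between occurrences. By \eqref{h: F},
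\[
|F(\xi)|\leq C|\xi|^{p+1},\qquad |f(\xi)|\leq C|\xi|^p.
\]
We set
\[
\gamma:=\frac{2(p+1)}{p-1},\qquad q:=\frac{p+1}p\in(1,2),\qquad \sigma:=\frac{p+3}{p+1}\in(1,2).
\]
The condition $p<p_S$ is equivalent to
\begin{equation}\label{eq: gamma>n}
\gamma>n,
\end{equation}
and direct computation gives
\begin{equation}\label{eq: exponents}
(\gamma-2)\,\frac{p+1}2=\gamma,\qquad (\gamma+2)\,\frac q2=\gamma,\qquad \frac{\gamma\sigma}2=\gamma-1.
\end{equation}

In this section and the next, $\Omega$ is either $\R^n$ or an arbitrary open half-space with outer unit normal $\nu$. Boundary terms are absent in the first case. We write $B_R=B_R(0)$ and define
\[
\mathcal A(\Omega,R):=\left\{v\in H^2(\Omega\cap B_R;\R^N):\ v\in K\text{ a.e.},\ v=0\text{ on }\partial\Omega\cap B_R\right\}.
\]
With $v\in\mathcal A(\Omega,R)$ we associate the residual and the weight
\[
h:=\Delta v+f(v),\qquad d(x):=(R-|x|)_+.
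\]
The Sobolev embedding gives $v\in L^{2p}$, and so $h\in L^2$. We extend $v$ and $h$ by zero outside $\Omega\cap B_R$.

\begin{lemma}\label{le: elliptic}
Every $v\in\mathcal A(\Omega,R)$ satisfies
\begin{align}
\int_\Omega d^\gamma|\nabla v|^2&\leq C\int_\Omega d^\gamma\left(|v|^{p+1}+|h|^q\right)+CR^n,\label{eq: Caccioppoli}\\
\int_{\partial\Omega}d^{\gamma+1}|\partial_\nu v|^2&\leq C\int_\Omega d^\gamma\left(|\nabla v|^2+|v|^{p+1}\right)+C\int_\Omega d^{\gamma+2}|h|^2.\label{eq: Rellich}
\end{align}
\end{lemma}

\begin{proof}
We test $-\Delta v=f(v)-h$ with $d^\gamma v$ and use $|\nabla d|\leq1$. This gives
\[
\int_\Omega d^\gamma|\nabla v|^2\leq C\int_\Omega d^\gamma|v|^{p+1}+\int_\Omega d^\gamma|h||v|+\frac12\int_\Omega d^\gamma|\nabla v|^2+C\int_\Omega d^{\gamma-2}|v|^2.
\]
Here $|h||v|\leq|h|^q+|v|^{p+1}$. By \eqref{eq: exponents}, also $d^{\gamma-2}|v|^2\leq d^\gamma|v|^{p+1}+1$ in $B_R$. This proves \eqref{eq: Caccioppoli}.

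Now let $\Omega$ be a half-space. We regard $\nu$ as a constant vector and put $\varphi=d^{\gamma+1}$. On $\partial\Omega\cap B_R$ we have $F(v)=0$ and $|\nabla v|=|\partial_\nu v|$. Multiplying $h=\Delta v+f(v)$ by $\varphi\,\partial_\nu v$ and integrating by parts, we therefore find
\[
\frac12\int_{\partial\Omega}\varphi|\partial_\nu v|^2
=\int_\Omega\varphi\,h\cdot\partial_\nu v+\sum_{j=1}^n\int_\Omega\partial_j\varphi\,\partial_jv\cdot\partial_\nu v-\int_\Omega\partial_\nu\varphi\left(\frac12|\nabla v|^2-F(v)\right).
\]
Since $|\nabla\varphi|\leq Cd^\gamma$ and $\varphi|h||\nabla v|\leq d^{\gamma+2}|h|^2+d^\gamma|\nabla v|^2$, we obtain \eqref{eq: Rellich}.
\end{proof}

The gradient structure gives the usual localized energy identity. Let
\[
Q_R:=(\Omega\cap B_R)\times(-R^2,R^2).
\]

\begin{lemma}\label{le: energy identity}
Let $u\in W^{2,1}_2(Q_R)\cap L^{2p}(Q_R)$ vanish on $(\partial\Omega\cap B_R)\times(-R^2,R^2)$. Let $\zeta$ be a Lipschitz function with compact support in $B_R\times(-R^2,R^2)$. Then
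\begin{equation}\label{eq: energy identity}
\iint_{Q_R}\zeta\,(\Delta u+f(u))\cdot u_t=\iint_{Q_R}\zeta_t\left(\frac12|\nabla u|^2-F(u)\right)-\sum_{j=1}^n\iint_{Q_R}\partial_j\zeta\,\partial_ju\cdot u_t.
\end{equation}
\end{lemma}

\begin{proof}
Let $u^\delta$ be a mollification of $u$ in time. Since $u^\delta_t$ vanishes on $\partial\Omega$, integration by parts in $x$ and in $t$ gives \eqref{eq: energy identity} for $u^\delta$. Near the support of $\zeta$ we have $u^\delta\to u$ in $W^{2,1}_2\cap L^{2p}$. Hence $f(u^\delta)\to f(u)$ in $L^2$ and $F(u^\delta)\to F(u)$ in $L^1$ there, and the identity passes to the limit.
\end{proof}

For the pointwise estimates we use the doubling lemma \cite[Lemma~5.1]{PQS1} in the following form.

\begin{lemma}\label{le: doubling}
Let $G$ be a proper open subset of a complete metric space $X$, and put $\delta(z)=\dist(z,X\setminus G)$. Let $M:G\to[0,\infty)$ be continuous and $k>0$. If $M(z_0)\delta(z_0)>2k$, then there is $z_1\in G$ such that $M(z_1)\geq M(z_0)$, $M(z_1)\delta(z_1)>2k$, and $M\leq2M(z_1)$ on the closed ball of radius $k/M(z_1)$ about $z_1$.
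\end{lemma}

\section{Upper bounds for the energy of approximate steady states}\label{sec: energy}

In this section we turn the qualitative property \eqref{h: L} into an inequality. The proof of the following proposition has two parts: a compactness argument at one scale (Lemma~\ref{le: one scale}) and a summation over all scales (Lemma~\ref{le: all scales}).

\begin{proposition}\label{prop: energy}
For each $\varepsilon>0$ there is $C_\varepsilon=C_\varepsilon(n,p,F,K)$ such that, for all $R>0$ and all $v\in\mathcal A(\Omega,R)$,
\begin{equation}\label{eq: main inequality}
\int_\Omega d^\gamma\left(|\nabla v|^2+|v|^{p+1}\right)\leq\varepsilon\int_\Omega d^{\gamma+2}|\Delta v+f(v)|^2+C_\varepsilon R^n.
\end{equation}
\end{proposition}

The zero extension of $v$ fails to be a steady state for two reasons: the residual $h$, and the jump of the normal derivative across $\partial\Omega$. We record both in the measure
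\[
\mu_v(E):=\int_{E\cap\Omega}|h|^q\dd x+\int_{E\cap\partial\Omega}|\partial_\nu v|^\sigma\dd S,\qquad E\subset B_R.
\]
The exponents are dictated by scaling. Suppose that $B_{L\rho}(y)\subset B_R$, and let $V(z)=\rho^{2/(p-1)}v(y+\rho z)$. Then $V\in\mathcal A(\rho^{-1}(\Omega-y),L)$, and for $E\subset B_L$,
\begin{equation}\label{eq: scaling}
\int_E|V|^{p+1}=\rho^{\gamma-n}\int_{y+\rho E}|v|^{p+1},\qquad \mu_V(E)=\rho^{\gamma-n}\mu_v(y+\rho E).
\end{equation}

\subsection{A single scale}

\begin{lemma}\label{le: one scale}
There is $L=L(n,p,F,K)\geq2$ with the following property. Let $v\in\mathcal A(\Omega,R)$ and $B_{L\rho}(y)\subset B_R$. Suppose that
\begin{equation}\label{eq: one scale hypotheses}
\rho^{\gamma-n}\int_{B_\rho(y)}|v|^{p+1}=1,\qquad
\left(\frac\rho2\right)^{\gamma-n}\int_{B_{\rho/2}(z)}|v|^{p+1}\leq1\quad\text{for all }z\in B_{L\rho}(y).
\end{equation}
Then $\rho^{\gamma-n}\mu_v(B_{L\rho}(y))\geq1/L$.
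\end{lemma}

\begin{proof}
Suppose that the assertion fails for $L=j$, for every integer $j\geq2$. By \eqref{eq: scaling}, there are sets $\Omega_j$, each equal to $\R^n$ or to a half-space, and functions $V_j\in\mathcal A(\Omega_j,j)$ such that
\[
\int_{B_1}|V_j|^{p+1}=1,\qquad \sup_{|z|<j-1}\int_{B_{1/2}(z)}|V_j|^{p+1}\leq2^{\gamma-n},\qquad \mu_{V_j}(B_j)<\frac1j.
\]
The zero extension of $V_j$ belongs to $H^1(B_j)$. For each fixed $m$, inequality \eqref{eq: Caccioppoli} with $R=2m$ shows that $(V_j)_{j>2m+1}$ is bounded in $H^1(B_m)$. Since $p<p_S$, the embedding $H^1(B_m)\subset L^{p+1}(B_m)$ is compact. So a subsequence converges in $L^{p+1}_{\mathrm{loc}}(\R^n)$ to a function $V:\R^n\to K$ with
\begin{equation}\label{eq: limit V}
\int_{B_1}|V|^{p+1}=1,\qquad \sup_{z\in\R^n}\int_{B_{1/2}(z)}|V|^{p+1}\leq2^{\gamma-n}.
\end{equation}
For $\psi\in C_0^\infty(\R^n;\R^N)$ and large $j$, Green's formula gives
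\[
\int_{\R^n}\big(V_j\cdot\Delta\psi+f(V_j)\cdot\psi\big)=\int_{\Omega_j}\big(\Delta V_j+f(V_j)\big)\cdot\psi-\int_{\partial\Omega_j}\partial_\nu V_j\cdot\psi .
\]
The right-hand side tends to zero by H\"older's inequality, because $\mu_{V_j}(B_j)\to0$. Hence $\Delta V+f(V)=0$ in $\mathcal D'(\R^n)$.

We claim that $V$ is bounded. Suppose that $\sup_z\|V\|_{L^s(B_1(z))}<\infty$ for some $s\in[p+1,\infty)$. By \eqref{eq: limit V}, this holds for $s=p+1$. Interior elliptic estimates then give $\sup_z\|V\|_{W^{2,s/p}(B_1(z))}<\infty$. By the Sobolev embedding, we may replace $s$ by any $s'\in[s,\infty]$ with
\[
\frac1s-\frac1{s'}<\frac2n-\frac{p-1}s.
\]
The right-hand side is at least $2/n-2/\gamma>0$, so we reach $s'=\infty$ in finitely many steps. Now \eqref{h: L} yields $V\equiv0$, which contradicts \eqref{eq: limit V}.
\end{proof}

\subsection{Summation over scales}

Lemma~\ref{le: one scale} applies only at points near which $v$ has no much finer structure. We shall charge every other point to such a point nearby. Condition \eqref{eq: gamma>n} ensures that the charges can be summed.

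\begin{lemma}\label{le: all scales}
Every $v\in\mathcal A(\Omega,R)$ satisfies
\begin{equation}\label{eq: all scales}
\int_\Omega d^\gamma|v|^{p+1}\leq C\int_{B_R}d^\gamma\dd\mu_v+CR^n.
\end{equation}
\end{lemma}

\begin{proof}
Let $g=|v|^{p+1}\in L^1(\R^n)$. We may assume that $g\not\equiv0$. For $x\in\R^n$ and $\lambda>0$, put
\[
\Theta(x,\lambda):=\lambda^{\gamma-n}\int_{B_\lambda(x)}g.
\]
By \eqref{eq: gamma>n}, this continuous function of $\lambda$ is nondecreasing, and strictly increasing where it is positive. It tends to $0$ as $\lambda\to0$ and to $\infty$ as $\lambda\to\infty$. Let $\rho(x)$ be the unique radius with $\Theta(x,\rho(x))=1$. Then
\[
\rho(x)\geq\|g\|_{L^1}^{-1/(\gamma-n)}>0.
\]
Moreover, $\Theta(z,\rho(x)+|x-z|)\geq1$ for all $x,z\in\R^n$, and therefore
\begin{equation}\label{eq: rho Lipschitz}
|\rho(x)-\rho(z)|\leq|x-z|.
\end{equation}

\emph{Step 1.} We show that
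\begin{equation}\label{eq: step 1}
\int_{B_R}d^\gamma g\leq C\int_{B_R}\left(\frac d\rho\right)^\gamma+CR^n.
\end{equation}
The function $\ell=\min\{\rho,d\}$ is $1$-Lipschitz and positive in $B_R$. Let $z\in B_R$ and $|x-z|<\ell(z)/2$. Then
\[
|x-z|<\ell(x)\leq\tfrac32\ell(z),\qquad d(x)\geq\tfrac12d(z).
\]
It follows that
\[
d(z)^\gamma\leq C\int_{\{x\in B_R:\,|x-z|<\ell(x)\}}d(x)^\gamma\ell(x)^{-n}\dd x.
\]
We multiply by $g(z)$ and integrate over $z\in B_R$. Since $\ell\leq\rho$, we have $\int_{B_{\ell(x)}(x)}g\leq\ell(x)^{n-\gamma}$. Fubini's theorem thus gives $\int_{B_R}d^\gamma g\leq C\int_{B_R}(d/\ell)^\gamma$. As $(d/\ell)^\gamma\leq1+(d/\rho)^\gamma$, this implies \eqref{eq: step 1}.

\emph{Step 2.} Let $L$ be given by Lemma~\ref{le: one scale}, and let $E=\{x\in B_R:d(x)\geq4L\rho(x)\}$. We show that for all $x\in E$,
\begin{equation}\label{eq: step 2}
\left(\frac{d(x)}{\rho(x)}\right)^\gamma\leq C\int_{B_R}\frac{d(z)^\gamma\rho(z)^{\gamma-n}}{(\rho(z)+|x-z|)^\gamma}\dd\mu_v(z).
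\end{equation}
Put $x_0=x$. As long as it is possible, choose $x_{k+1}\in B_{L\rho(x_k)}(x_k)$ with $\rho(x_{k+1})<\rho(x_k)/2$. Since $\rho$ has a positive lower bound, the process stops at some point $y$. The ball $B=B_{L\rho(y)}(y)$ then satisfies
\begin{equation}\label{eq: good ball}
\rho\geq\tfrac12\rho(y)\quad\text{in }B,\qquad B\subset B_{2L\rho(x)}(x).
\end{equation}
The inclusion holds because $\sum_k\rho(x_k)\leq2\rho(x)$. Since $x\in E$, it implies that $B\subset B_R$ and that $d\geq d(x)/2$ in $B$.

The first property in \eqref{eq: good ball} gives $\Theta(z,\rho(y)/2)\leq1$ for $z\in B$. Hence \eqref{eq: one scale hypotheses} holds with radius $\rho(y)$, and Lemma~\ref{le: one scale} yields
\[
\int_B\rho(z)^{\gamma-n}\dd\mu_v(z)\geq2^{n-\gamma}\rho(y)^{\gamma-n}\mu_v(B)\geq\frac{2^{n-\gamma}}L.
\]
For $z\in B$, we infer from \eqref{eq: rho Lipschitz} and \eqref{eq: good ball} that $\rho(z)+|x-z|\leq5L\rho(x)$. Consequently
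\[
\frac{d(z)}{\rho(z)+|x-z|}\geq\frac1{10L}\,\frac{d(x)}{\rho(x)},\qquad z\in B.
\]
The last two displays prove \eqref{eq: step 2}.

\emph{Step 3.} By \eqref{eq: gamma>n}, for every $z$ we have
\[
\int_{\R^n}\frac{\rho(z)^{\gamma-n}}{(\rho(z)+|x-z|)^\gamma}\dd x=\int_{\R^n}\frac{\mathrm dx}{(1+|x|)^\gamma}<\infty.
\]
Integrating \eqref{eq: step 2} over $E$, we obtain $\int_E(d/\rho)^\gamma\leq C\int_{B_R}d^\gamma\dd\mu_v$. In $B_R\setminus E$ we have $d/\rho<4L$. Together with \eqref{eq: step 1}, this gives \eqref{eq: all scales}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: energy}]
Write
\[
I=\int_\Omega d^\gamma\left(|\nabla v|^2+|v|^{p+1}\right),\qquad D=\int_\Omega d^{\gamma+2}|h|^2.
\]
Both quantities are finite. From \eqref{eq: Caccioppoli} and \eqref{eq: all scales} we get
\[
I\leq C\int_\Omega d^\gamma|h|^q+C\int_{\partial\Omega}d^\gamma|\partial_\nu v|^\sigma+CR^n.
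\]
Let $\eta>0$. Since $q,\sigma<2$, Young's inequality and \eqref{eq: exponents} show that, in $B_R$,
\begin{align*}
d^\gamma|h|^q&=\left(d^{\gamma+2}|h|^2\right)^{q/2}\leq\eta\,d^{\gamma+2}|h|^2+C_\eta,\\
d^\gamma|\partial_\nu v|^\sigma&=d\left(d^\gamma|\partial_\nu v|^2\right)^{\sigma/2}\leq\eta\,d^{\gamma+1}|\partial_\nu v|^2+C_\eta\,d.
\end{align*}
Using $\int_{\partial\Omega}d\leq CR^n$ and \eqref{eq: Rellich}, we arrive at
\[
I\leq C\eta\,(I+D)+C_\eta R^n,
\]
where $C$ does not depend on $\eta$. For small $\eta$ this is \eqref{eq: main inequality}.
\end{proof}

\section{Nonexistence of entire solutions. Proof of Theorem~\ref{thm: Liouville}}\label{sec: Liouville}

We now apply Proposition~\ref{prop: energy} at each fixed time. In this section, constants may also depend on $a$.

\begin{lemma}\label{le: dissipation}
Assume \eqref{h: A}, and let $\Omega=\R^n$ or $\Omega=\R^n_+$. Let $u:Q_R\to K$ be a strong solution of \eqref{sys: main} that vanishes on $(\partial\Omega\cap B_R)\times(-R^2,R^2)$. Then
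\begin{equation}\label{eq: universal dissipation}
\iint_{Q_{R/4}}|u_t|^2+R^{-2}\iint_{Q_{R/4}}\left(|\nabla u|^2+|u|^{p+1}\right)\leq CR^{n-\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
The function $R^{2/(p-1)}u(Rx,R^2t)$ solves \eqref{sys: main} in $Q_1$ with the matrix $A(Rx,R^2t)$, which again satisfies \eqref{h: A}. Under this change, \eqref{eq: universal dissipation} becomes the same estimate with $R=1$. So we may assume that $R=1$.

Put $d(x,t)=(1-|t|-|x|)_+$ and
\[
\mathcal D=\iint_{Q_1}d^{\gamma+2}|u_t|^2,\qquad \mathcal E=\iint_{Q_1}d^\gamma\left(|\nabla u|^2+|u|^{p+1}\right).
\]
Both quantities are finite. By \eqref{sys: main} and \eqref{h: A},
\begin{equation}\label{eq: two inequalities}
(\Delta u+f(u))\cdot u_t\geq a|u_t|^2,\qquad |\Delta u+f(u)|\leq a^{-1}|u_t|.
\end{equation}
We use \eqref{eq: energy identity} with $\zeta=(d-\delta)_+^{\gamma+2}$ and let $\delta\searrow0$. Since $d$, $|d_t|$ and $|\nabla d|$ are at most $1$, the first inequality in \eqref{eq: two inequalities} gives
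\[
a\mathcal D\leq C\mathcal E+C\iint_{Q_1}d^{\gamma+1}|\nabla u||u_t|\leq C\mathcal E+C\sqrt{\mathcal E\mathcal D}.
\]
Hence $\mathcal D\leq C_1\mathcal E$ with a constant $C_1=C_1(n,p,F,a)>0$.

For almost every $t\in(-1,1)$, the function $u(\cdot,t)$ restricts to an element of $\mathcal A(\Omega,1-|t|)$. We apply Proposition~\ref{prop: energy} to it, use the second inequality in \eqref{eq: two inequalities}, and integrate in time. This yields
\[
\mathcal E\leq\varepsilon a^{-2}\mathcal D+2C_\varepsilon.
\]
The choice $\varepsilon=a^2/(2C_1)$ gives $\mathcal E+\mathcal D\leq C$. Since $d\geq1/2$ in $Q_{1/4}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: Liouville}]
Let $R\to\infty$ in \eqref{eq: universal dissipation}. In view of \eqref{eq: gamma>n}, we find that $u_t=0$ almost everywhere. So $u(x,t)=v(x)$, and the second term in \eqref{eq: universal dissipation} gives
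\[
\int_{\Omega\cap B_{R/4}}|v|^{p+1}\leq CR^{n-\gamma}\qquad\text{for all }R>0.
\]
Letting $R\to\infty$ once more, we conclude that $v=0$.
\end{proof}

\section{Universal estimates. Proof of Theorem~\ref{thm: universal}}\label{sec: universal}

We follow the rescaling scheme of \cite{PQS2}. In part (i), the rescaled matrices are only measurable and need not converge. This causes no difficulty, because Lemma~\ref{le: dissipation} removes the time derivative in the limit.

\begin{proof}[Proof of Theorem~\ref{thm: universal}]
(i). The solutions under consideration are continuous by the Sobolev embedding. Equip $\R^n\times\R$ with the metric $\max\{|x-y|,|t-s|^{1/2}\}$. Let $\delta$ be the distance to the complement of $\Omega\times(0,T)$, and let $M=|u|^{(p-1)/2}$. It suffices to bound $M\delta$ by a constant that depends only on $n,p,F,K,a$.

If there is no such constant, then for each $j\in\mathbb N$ there are $\Omega_j$, $T_j$, $A_j$ and $u_j$ such that $M_j\delta_j>2j$ at some point. Let $(x_j,t_j)$ be the point provided by Lemma~\ref{le: doubling} with $k=j$. Put $\lambda_j=1/M_j(x_j,t_j)$ and
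\begin{equation}\label{eq: rescaled}
U_j(y,s)=\lambda_j^{2/(p-1)}u_j(x_j+\lambda_jy,\,t_j+\lambda_j^2s).
\end{equation}
In $B_j\times(-j^2,j^2)$ we then have
\[
\tilde A_j\partial_sU_j=\Delta U_j+f(U_j),\qquad |U_j|\leq2^{2/(p-1)},\qquad |U_j(0,0)|=1,
\]
where $\tilde A_j$ is diagonal and satisfies \eqref{h: A}.

Each component of $U_j$ solves a uniformly parabolic scalar equation with a bounded right-hand side. By the Krylov--Safonov theorem \cite{KS}, the $U_j$ are bounded in a H\"older space on every compact set. A subsequence therefore converges locally uniformly to a bounded continuous function $U:\R^n\times\R\to K$ with $|U(0,0)|=1$. By Lemma~\ref{le: dissipation} with $R=j$, we have $\partial_sU_j\to0$ in $L^2_{\mathrm{loc}}$, and hence also $\tilde A_j\partial_sU_j\to0$. So $U$ is independent of $s$ and solves $\Delta U+f(U)=0$. This contradicts \eqref{h: L}.

(ii). Now let $M(t)=\|u(\cdot,t)\|_{L^\infty(\Omega)}^{p-1}$. If \eqref{eq: global estimate} fails for every $C$, then there are $u_j$ and $T_j$ such that
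\[
M_j(t)>2j\left(1+\frac1{\min\{t,T_j-t\}}\right)\qquad\text{for some }t\in(0,T_j).
\]
We apply Lemma~\ref{le: doubling} with $X=\R$, $G=(0,T_j)$ and $k=j$. It provides $t_j$ with $M_j(t_j)>2j$ such that the interval $|t-t_j|\leq j/M_j(t_j)$ lies in $(0,T_j)$ and $M_j\leq2M_j(t_j)$ on it.

Choose $x_j\in\overline\Omega$ with $|u_j(x_j,t_j)|^{p-1}=M_j(t_j)$, put $\lambda_j=M_j(t_j)^{-1/2}\to0$, and define $U_j$ by \eqref{eq: rescaled}. Then $|U_j(0,0)|=1$. In $\lambda_j^{-1}(\Omega-x_j)\times(-j,j)$ we have $|U_j|\leq2^{1/(p-1)}$ and
\[
|A\partial_sU_j-\Delta U_j-f(U_j)|\leq C\lambda_j^{2(p-\theta)/(p-1)}\to0.
\]
Along a subsequence, the domains $\lambda_j^{-1}(\Omega-x_j)$ converge locally smoothly to a set $H$, which is $\R^n$ or a half-space, and $0\in\overline H$. The interior and boundary $L^m$ estimates for the scalar heat equation \cite{LSU} bound $U_j$ locally in $W^{2,1}_m$ for every $m<\infty$. Passing to a further subsequence, we obtain a bounded $K$-valued strong solution $U$ of \eqref{sys: main} in $H\times\R$. It is continuous up to the boundary, satisfies the same boundary condition, and has $|U(0,0)|=1$.

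If $H$ is a half-space and the condition is of Neumann type, we extend $U$ to $\R^n\times\R$ by even reflection. In every case, after a rigid motion of $\R^n$, the function $U$ contradicts Theorem~\ref{thm: Liouville}.
\end{proof}

It remains to verify \eqref{h: L} for the prototype. In the cooperative case this is a standard application of the method of moving spheres \cite{LZ,RZ}. We include the argument in order to cover all $N$ and $r$.

\begin{proof}[Proof of Corollary~\ref{cor: GP}]
The functions $\sqrt{d_i}\,u_i$ solve \eqref{sys: main} with $A=\diag(1/d_i)$, $K=[0,\infty)^N$ and
\[
F(\xi)=\frac1{2r+2}\sum_{i,j=1}^N\tilde\beta_{ij}|\xi_i|^{r+1}|\xi_j|^{r+1},\qquad \tilde\beta_{ij}=\beta_{ij}(d_id_j)^{-(r+1)/2}.
\]
This $F$ satisfies \eqref{h: F}, and $(\tilde\beta_{ij})$ inherits the assumption (a) or (b). By Theorems~\ref{thm: Liouville} and~\ref{thm: universal}, we only have to check \eqref{h: L}. Bounded weak steady states are classical, because $f$ is locally H\"older continuous.

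In case (b) we use the theorem of Quittner and Souplet \cite{QS}: for $n\leq3$ and a symmetric strictly copositive matrix, the system $-\Delta U_i=\sum_j\tilde\beta_{ij}U_iU_j^2$ has no nontrivial bounded nonnegative solution in $\R^n$. See also \cite{DWW} for $N=2$ and \cite{TTVW} for $n\leq2$.

In case (a), let $U\not\equiv0$ be a bounded nonnegative steady state. Each component is superharmonic, and so it is either positive or identically zero. After discarding the zero components, we have $U_i>0$ and $f_i(U)>0$ for all $i$. In particular, $U$ is not constant. This is impossible for $n\leq2$, where positive superharmonic functions are constant.

Let $n\geq3$, and take any point as the origin. For $|x|\geq\lambda>0$, the Kelvin transform $U^\lambda(x)=(\lambda/|x|)^{n-2}U(\lambda^2x/|x|^2)$ satisfies
\[
-\Delta U^\lambda=(\lambda/|x|)^{\omega}f(U^\lambda),\qquad \omega:=n+2-p(n-2)>0.
\]
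Call $\lambda$ \emph{good} if $U^\lambda\leq U$ componentwise in $\{|x|\geq\lambda\}$.

All small $\lambda$ are good. Indeed, there is $\varrho_0>0$ such that $\varrho\mapsto\varrho^{(n-2)/2}U_i(\varrho e)$ increases on $(0,\varrho_0]$ for all $i$ and all unit vectors $e$. This gives the inequality for $\lambda\leq|x|\leq\varrho_0$. For $|x|\geq\varrho_0$, superharmonicity gives $U_i\geq c|x|^{2-n}$ with $c>0$, whereas $U_i^\lambda\leq C\lambda^{n-2}|x|^{2-n}$.

Suppose that $\bar\lambda=\sup\{\mu:\text{all }\lambda\in(0,\mu]\text{ are good}\}$ is finite. Then $W=U-U^{\bar\lambda}\geq0$. Since $f_i$ is nondecreasing in each variable on $K$,
\[
-\Delta W_i\geq\big(1-(\bar\lambda/|x|)^\omega\big)f_i(U^{\bar\lambda})>0\qquad\text{for }|x|>\bar\lambda.
\]
By the maximum principle and Hopf's lemma, $W_i>0$ for $|x|>\bar\lambda$, the radial derivative of $W_i$ is positive on $|x|=\bar\lambda$, and $W_i\geq c|x|^{2-n}$ for $|x|\geq2\bar\lambda$.

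Hence there is $\delta>0$ such that, for $\lambda$ slightly larger than $\bar\lambda$, the function $U_i-U_i^\lambda$ is radially increasing in $\lambda\leq|x|\leq\bar\lambda+\delta$. It vanishes on $|x|=\lambda$, so it is nonnegative in this annulus. It is also nonnegative for $|x|\geq\bar\lambda+\delta$, because $|x|^{n-2}U^\lambda\to|x|^{n-2}U^{\bar\lambda}$ uniformly there as $\lambda\to\bar\lambda$. This contradicts the definition of $\bar\lambda$.

Thus every $\lambda$ is good. Equivalently, $\varrho\mapsto\varrho^{(n-2)/2}U_i(x_0+\varrho e)$ is nondecreasing on $(0,\infty)$ for every centre $x_0$ and every unit vector $e$. Taking $x_0=x-\varrho e$, we get
\[
e\cdot\nabla U_i(x)\geq-\frac{n-2}{2\varrho}\,U_i(x)\qquad\text{for all }\varrho>0.
\]
Letting $\varrho\to\infty$ shows that $U$ is constant, a contradiction.
\end{proof}

\section{A nonconstant self-similar profile. Proof of Theorem~\ref{thm: profile}}\label{sec: profile}

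Let $n=1$, $p=3/2$ and $A=\diag(\tau_1,\tau_2,\tau_3)$. The function $(-t)^{-2}U(x/\sqrt{-t})$ solves \eqref{sys: main} exactly when
\begin{equation}\label{eq: profile}
\tau_i\left(2U_i+\tfrac12yU_i'\right)-U_i''=f_i(U),\qquad y\in\R,\quad i=1,2,3.
\end{equation}
We choose $U$ first and read off $f$ along the curve $U$. The point is to arrange that these values come from a homogeneous potential.

Put $s=1/(1+y^2)$. For every integer $k\geq2$,
\[
\left(2+\tfrac12y\partial_y\right)s^k=(2-k)s^k+ks^{k+1},\qquad
-\partial_y^2s^k=-k(4k+2)s^{k+1}+4k(k+1)s^{k+2}.
\]
Thus, for a quadratic polynomial $P$, there are polynomials $G$ and $H$ with
\begin{equation}\label{eq: G and H}
\left(2+\tfrac12y\partial_y\right)\big(s^2P(s)\big)=s^3G(s),\qquad -\partial_y^2\big(s^2P(s)\big)=s^3H(s).
\end{equation}
We use the following three polynomials:
\[
\begin{array}{c|c|c|c}
i&P_i&G_i&H_i\\ \hline
1&76-10s+s^2&162-32s+4s^2&-1520+2244s-552s^2+80s^3\\
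2&s-s^2&-1+5s-4s^2&-42s+120s^2-80s^3\\
3&s^2&-2s+4s^2&-72s^2+80s^3
\end{array}
\]
Further, let
\[
(w_1,w_2,w_3)=(1,\,137092,\,4386),\qquad (m_1,m_2,m_3)=(73953,\,108,\,4725),
\]
and put $\tau_i=m_i/w_i$. Define $\Pi,\Phi:\R\to\R^3$ by
\[
\Pi_i=\sqrt{w_i}\,P_i,\qquad \Phi_i=\sqrt{w_i}\,(\tau_iG_i+H_i).
\]
By \eqref{eq: G and H}, the function $U=s^2\Pi(s)$ turns the left-hand side of \eqref{eq: profile} into $s^3\Phi_i(s)$. The next lemma contains the compatibility condition. A dot denotes $\mathrm d/\mathrm ds$.

\begin{lemma}\label{le: compatibility}
The polynomial $\phi=\frac25\,\Pi\cdot\Phi$ satisfies $\dot\phi=\dot\Pi\cdot\Phi$. Moreover, $\Pi_1$, $\Phi_1$ and $\phi$ are positive on $[0,1]$.
\end{lemma}

\begin{proof}
Write $[P,Z]=2P\dot Z-3\dot PZ$. The first assertion is equivalent to $2\Pi\cdot\dot\Phi-3\dot\Pi\cdot\Phi=0$, that is, to
\[
\sum_{i=1}^3\big(m_i[P_i,G_i]+w_i[P_i,H_i]\big)=0.
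\]
Expanding the products, we find
\[
\begin{array}{c|c|c}
i&[P_i,G_i]&[P_i,H_i]\\ \hline
1&-4-76s+88s^2-8s^3&295488-136248s+33024s^2-1296s^3\\
2&3-11s+16s^2-8s^3&42s-48s^2\\
3&8s^2-8s^3&144s^3
\end{array}
\]
The coefficients of $1$, $s$, $s^2$ and $s^3$ in the sum are therefore
\begin{align*}
&-295812+324+295488=0,\\
&-5620428-1188-136248+5757864=0,\\
&6507864+1728+37800+33024-6580416=0,\\
&-591624-864-37800-1296+631584=0.
\end{align*}

On $[0,1]$ we have $P_1\geq67$, $G_1\geq130$ and $H_1\geq-2072$. Hence $\Phi_1>9\cdot10^6$ and $\Pi_1\Phi_1>6\cdot10^8$. For $i=2,3$ we have $|P_i|\leq1$, $|G_i|\leq10$ and $|H_i|\leq242$, so that
\[
|\Pi_2\Phi_2|+|\Pi_3\Phi_3|\leq10(m_2+m_3)+242(w_2+w_3)<4\cdot10^7.
\]
This shows that $\phi>0$ on $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: profile}]
Let $K=\{\lambda\Pi(s):\lambda\geq0,\ 0\leq s\leq1\}$. This is a closed cone in $[0,\infty)^3$. Since $P_1,P_2,P_3$ span the polynomials of degree at most two, there are linear forms $\eta_0,\eta_1$ on $\R^3$ with $\eta_0(\Pi(s))=1$ and $\eta_1(\Pi(s))=s$ for all $s$. On the half-space $\{\eta_0>0\}$, put $S=\eta_1/\eta_0$ and
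\[
F_0(\xi)=\eta_0^{5/2}\,\phi(S)+\eta_0^{3/2}\,\Phi(S)\cdot\big(\xi-\eta_0\Pi(S)\big).
\]
This function is smooth and homogeneous of degree $5/2$.

At a point $\xi=\lambda\Pi(s)$ of $K\setminus\{0\}$ we have $\eta_0=\lambda$, $S=s$ and $\xi-\eta_0\Pi(S)=0$. So $F_0(\xi)=\lambda^{5/2}\phi(s)>0$. By Lemma~\ref{le: compatibility}, the differential at this point is
\begin{align*}
\mathrm dF_0&=\lambda^{3/2}\left(\tfrac52\phi-\Phi\cdot\Pi\right)\mathrm d\eta_0+\lambda^{5/2}\big(\dot\phi-\Phi\cdot\dot\Pi\big)\,\mathrm dS+\lambda^{3/2}\,\Phi\cdot\mathrm d\xi\\
&=\lambda^{3/2}\,\Phi(s)\cdot\mathrm d\xi.
\end{align*}
Choose $\chi\in C^\infty(\R^3\setminus\{0\};[0,1])$, homogeneous of degree zero, equal to $1$ near $K\setminus\{0\}$, and supported in the open cone $\{\eta_0>0,\ F_0>0\}$. Define
\[
F=\chi F_0+(1-\chi)|\xi|^{5/2},\qquad F(0)=0.
\]
Then $F$ satisfies \eqref{h: F} with $p=3/2$, and it is smooth and positive away from the origin. Its gradient satisfies
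\[
f(\lambda\Pi(s))=\lambda^{3/2}\Phi(s),\qquad \lambda\geq0,\quad 0\leq s\leq1.
\]
Taking $\lambda=s^2$, we see that $U=s^2\Pi(s)$ solves \eqref{eq: profile}. This profile is smooth, bounded and $K$-valued. It is not constant, since $U(0)\neq0$ and $U(y)\to0$ as $|y|\to\infty$.

Finally, we check \eqref{h: L}. By Lemma~\ref{le: compatibility}, $f_1>0$ on $K\setminus\{0\}$. Let $V:\R\to K$ be a bounded steady state. Then $V_1$ is concave and bounded, and hence constant. Therefore $f_1(V)\equiv0$, which forces $V\equiv0$.
\end{proof}

\end{document}
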